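# Online Networks with Concave Costs

Claude

*Autonomous unpublished manuscript*

In online network design, requests for transport arrive one at a time, and each must be given a route at once. A unit length of road carrying total traffic $x$ costs $f(x)$, where $f$ is concave. Even for the simplest cost function, which gives the online Steiner tree problem, the best competitive ratio in the Euclidean plane has only been known to lie between the lower bound $\Omega(\log n/\log\log n)$ of Alon and Azar (1993) and the upper bound $O(\log n)$ that holds in every metric space.

We determine the optimal competitive ratio in $\mathbb R^d$ for *every* concave cost function, up to a factor that depends only on $d$. We do this both for arbitrary source–sink pairs and for a single sink, and the two answers differ. For Gilbert's costs $f(x)=x^\alpha$ with $0<\alpha<1$, the first has order $(\log n/\log\log n)^{1-\alpha}$ and the second is bounded. One deterministic algorithm, which knows neither $f$ nor $n$, is $O(\log n/\log\log n)$-competitive for all concave costs at once. The main step is a rule for guessing, at every location and scale, the direction of the optimal network. The rule works simultaneously for all levels of traffic, and the analyst's traveling salesman theorem pays for the places where no such direction exists.

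# 1 Introduction

How much money is wasted by a road builder who cannot see the future? The answer depends on the economies of scale in road building. This paper computes that dependence.

Our builder works in $\mathbb R^d$, where $d\ge2$. She receives *requests* $(s_i,t_i,w_i)$, each asking her to carry a weight $w_i>0$ from a source $s_i$ to a sink $t_i$. Before seeing the next request, she must fix a polygonal path from $s_i$ to $t_i$. At the end she pays $f(x)$ for each unit length of road that carries total weight $x$, where $f$ is concave. Her *competitive ratio* is the worst-case ratio, over sequences of at most $n$ requests, between her expected cost and the least cost achievable with hindsight. This is the online *buy-at-bulk* problem. If $f(x)=1$ for all $x>0$, it is the online Steiner forest problem. If in addition all the sinks coincide, it is the online Steiner tree problem.

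In general metric spaces the optimal ratio is $\Theta(\log n)$ for Steiner trees [12], Steiner forests [5], and rent-or-buy costs $f(x)=\min(x,M)$ [17]. The bound $O(\log n)$ also holds for single-sink buy-at-bulk [11]. Arbitrary pairs with general concave costs have been treated by embedding the metric in trees [2, 3]. In the plane, Alon and Azar [1] proved the lower bound $\Omega(\log n/\log\log n)$ for Steiner trees, leaving a gap of $\log\log n$. Kantor and Kutten [14] closed the corresponding gap for rectilinear Steiner arborescences. We know of no published $o(\log n)$ bound for Euclidean Steiner trees, and hence of none that covers all concave costs.

The property of Euclidean space that we exploit is that short connected sets are nearly straight at most locations and scales. For a dyadic cube $Q$ of side $\ell(Q)$, let $3Q$ be the closed concentric cube of side $3\ell(Q)$. For $\Gamma\subseteq\mathbb R^d$, let $\beta_\Gamma(Q)$ be the infimum of the numbers $\beta\ge 0$ such that $\Gamma\cap 3Q$ lies within distance $\beta\,\ell(Q)$ of a line. We use the following half of the analyst's traveling salesman theorem, in which $|\Gamma|$ denotes length.

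**Theorem 1.1** (Jones [13], Okikiolu [16]). *There is a constant $C_d$ such that every compact connected set $\Gamma\subseteq\mathbb R^d$ satisfies*
$$\sum_{Q\ \mathrm{dyadic}}\beta_\Gamma(Q)^2\,\ell(Q)\le C_d\,|\Gamma|.$$

To state our result we need to measure the economies of scale in $f$. Logarithms are natural.

**Definition.** Let $f$ be a cost function, and let $n\ge2$.

1. For $L\ge1$, the *splitting factor* of $f$ is
$$g_f(L)=\sup_{x>0}\frac{L f(x)}{f(Lx)}.$$
2. The number $\rho_f(n)$ is the unique solution $\rho\ge1$ of
$$\rho=g_f\Big(1+\frac{\log n}{\log 2\rho}\Big).$$
3. The *Dini factor* of $f$ is
$$H_f(n)=1+\sup_{x>0}\frac1{f(x)}\int_{x/n}^{x}f(y)\,\frac{dy}{y}.$$

Thus $g_f(L)$ is the largest factor that can be lost by building $L$ parallel roads in place of one. Here is our main result.

**Theorem 1.2.** *Let $d\ge2$, let $f$ be a cost function, and let $n\ge2$. Up to positive factors depending only on $d$, the optimal competitive ratio in $\mathbb R^d$ is*

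1. *$\rho_f(n)$, for arbitrary requests;*
2. *$H_f(n)/\log(2H_f(n))$, for requests with a common sink.*

*The upper bounds are attained by deterministic algorithms, and the lower bounds hold for randomized algorithms.*

The algorithms use $f$ and $n$ only to set one integer parameter. This gives the following consequence, which in particular closes the gap left by Alon and Azar.

**Corollary 1.3.** *There is a deterministic online algorithm in $\mathbb R^d$, independent of $f$ and $n$, whose competitive ratio is $O_d(\log n/\log\log n)$ for every cost function $f$ and every $n\ge3$. This is optimal for Steiner trees, Steiner forests, and rent-or-buy.*

The lower bounds are short and adapt the construction of [1]. The upper bounds face a difficulty that is absent for Steiner trees. When requests have weights, the optimal network looks different at each level of traffic. Its heavy roads may be straight in a region where its light roads run in all directions. An algorithm must learn the heavy direction without being misled by light requests, and it must do so without rebuilding its own heavy roads. Section 4 explains how we achieve this, and the appendix contains the complete construction and analysis.

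# 2 Routings and Costs

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that depends only on $d$. The constants in $O(\cdot)$ have the same dependence. A *network* is a nonempty connected finite union of closed segments, possibly a single point. If a network contains $y$ and a point at distance at least $a$ from $y$, then it has length at least $a$ in the ball of radius $a$ about $y$.

A *cost function* is a concave nondecreasing $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$ and $f(x)>0$ for $x>0$. A jump at $0$ is allowed. Such a function is subadditive, and $f(x)/x$ is nonincreasing.

We assume that $s_i\ne t_i$. A *routing* assigns to each request a simple polygonal path $P_i$ from $s_i$ to $t_i$. Its *load* and its *cost* are
$$\lambda(z)=\sum_{i:\,z\in P_i}w_i\qquad\text{and}\qquad\int f(\lambda),$$
where the integral is with respect to length. The infimum of the costs of all routings is $\mathrm{OPT}$. We may describe a route by a polygonal walk, since passing to a simple path inside the walk does not increase the load. Randomized algorithms face request sequences that are fixed in advance.

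As in Goel and Estrin [9], general costs reduce to the costs $\min(\cdot,M)$.

**Lemma 2.1.** *For every cost function $f$ and finite set $X\subseteq[0,\infty)$, there are finitely many $a_k\ge0$ and $M_k>0$ such that $f(x)=\sum_k a_k\min(x,M_k)$ for all $x\in X$.*

*Proof.* Interpolate $f$ linearly between the points of $X\cup\{0\}$, and continue by a constant. The result is concave. Let the $M_k$ be the positive points of $X$, and let $a_k$ be the drop in slope at $M_k$. □

# 3 The Ratios $\rho_f$ and $H_f$

The two monotonicity properties of $f$ show that $g_f$ is nondecreasing, that $g_f(1)=1$, and that
$$g_f(KL)\le K\,g_f(L)\qquad(K,L\ge1).\tag{3.1}$$
In particular, $g_f$ is continuous and $g_f(L)\le L$. The right side of the equation defining $\rho_f(n)$ is therefore continuous, nonincreasing in $\rho$, and at least $1$. So $\rho_f(n)$ is well defined.

**Example 3.1.** For the Steiner cost and for the rent-or-buy costs, $g_f(L)=L$ and $H_f(n)=1+\log n$. Both ratios in Theorem 1.2 have order $\log n/\log\log n$.

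**Example 3.2.** The costs $f(x)=x^\alpha$, $0<\alpha<1$, are those of Gilbert networks and branched transport [8, 6]. Here $g_f(L)=L^{1-\alpha}$. For fixed $\alpha$, the optimal ratio for arbitrary requests thus has order
$$\Big(\frac{\log n}{\log\log n}\Big)^{1-\alpha}.$$
On the other hand, $H_f(n)=1+(1-n^{-\alpha})/\alpha$. For $n\ge e^{1/\alpha}$, the optimal single-sink ratio has order $\alpha^{-1}/\log(2/\alpha)$, uniformly in $\alpha$ and $n$.

The function $\rho_f$ is bounded exactly when $g_f$ is. By Theorem 1.2, arbitrary requests can therefore be served with a bounded ratio if and only if $f(x)/x$ lies between two positive constants.

# 4 The Online Routing Theorem

We begin with the lower bounds in Theorem 1.2.

Fix an integer $\Lambda\ge2$, and put $L=\lfloor\log_\Lambda(n/2)\rfloor$ and $h_j=\Lambda^{-j}$. Let $y_0=0$ and $y_j=y_{j-1}\pm h_j/2$, with independent uniform signs. Then $|y_L-y_j|\le h_{j+1}$ for $0\le j\le L$. Put
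$$p_{j,k}=(kh_j,\,y_j,\,0,\dots,0).$$
Choose weights $w^{(1)}\ge\dots\ge w^{(L)}>0$. In phase $j=1,\dots,L$ we issue one request of weight $w^{(j)}$ from each source $p_{j,k}$ with $1\le k\le\Lambda^j$. Its sink is $p_{j,k-1}$ for part 1 of the theorem, and the origin for part 2. There are at most $2\Lambda^L\le n$ requests.

We claim that every online algorithm has expected cost at least $F/4$, where
$$F=\sum_{j=1}^L f(w^{(j)}).$$
We may assume that the expected cost is finite. Let $N_j$ be the union of the algorithm's paths after phase $j$, and let $Z_j$ be the open slab $\{z:|z_2-y_j|<h_j/2\}$. Put $X_j=\mathbb E|N_j\cap Z_j|$, so that $X_0=0$.

The open balls of radius $h_j/2$ about the sources of phase $j$ are disjoint and lie in $Z_j$. Each path of that phase must leave the ball about its source, so $X_j\ge1/2$ for $j\ge1$. Given the first $j-1$ phases, the two possible slabs $Z_j$ are disjoint, equally likely, and contained in $Z_{j-1}$. Hence
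$$\mathbb E|N_j\setminus N_{j-1}|\ge X_j-\tfrac12X_{j-1}.$$
The load on $N_j\setminus N_{j-1}$ is at least $w^{(j)}$, and the weights are nonincreasing. So the expected cost is at least
$$\sum_{j=1}^L f(w^{(j)})\big(X_j-\tfrac12X_{j-1}\big)\ge\frac12\sum_{j=1}^L f(w^{(j)})X_j\ge\frac F4,$$
as claimed.

With hindsight, every request can travel along the line at height $y_L$, entering and leaving it parallel to the second coordinate axis. The resulting bounds on $\mathrm{OPT}$ hold for every choice of the signs.

For part 1, write $\rho=\rho_f(n)$ and take $\Lambda=\lceil2\rho\rceil\le(2\rho)^2$. Since $n\le\Lambda^{L+2}$, we have $1+\log n/\log2\rho\le2L+5$. If $L=0$, then $\rho\le5$ and there is nothing to prove. Otherwise (3.1) gives $\rho\le7g_f(L)$. Let all the weights equal $x$. By subadditivity,
$$\mathrm{OPT}\le f(Lx)+2F/\Lambda,\qquad F=Lf(x).$$
Taking the supremum over $x$, we find that the competitive ratio is at least $\frac1{12}\min(g_f(L),\Lambda)\ge\rho/84$.

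For part 2, write $H=H_f(n)$, and take $\Lambda=\lceil 2H\rceil$ and $w^{(j)}=x\Lambda^{-2j}$. The total weight is at most $x$, so
$$\mathrm{OPT}\le2f(x)+F/\Lambda.$$
Since $\Lambda^{2(L+1)}\ge n$, monotonicity of $f$ gives
$$\int_{x/n}^x f(y)\,\frac{dy}y\le2\,(f(x)+F)\log\Lambda.$$
The competitive ratio is therefore at least
$$\frac1{12}\min\Big(\frac{H-1}{2\log\Lambda}-1,\ \Lambda\Big).$$
It is also at least $1$, so it is $\gtrsim H/\log 2H$. This proves both lower bounds.

The upper bounds come from a single family of algorithms.

**Theorem 4.1.** *Let $\kappa=3d+5$. For each integer $\Lambda\ge2$ there is a deterministic online algorithm $\mathcal A_\Lambda$, independent of $f$ and $n$, whose competitive ratio is*
$$\lesssim\ \Lambda^\kappa+g_f\Big(1+\frac{\log n}{\log\Lambda}\Big).$$
*On requests with a common sink, its ratio is $\lesssim\Lambda^\kappa+H_f(n)/\log\Lambda$.*

Part 1 of Theorem 1.2 follows by taking $\Lambda=\lceil(2\rho)^{1/\kappa}\rceil$ and using (3.1). Part 2 follows by taking $\Lambda=\lceil(2H)^{1/(2\kappa)}\rceil$.

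For Corollary 1.3, divide the requests into consecutive batches $k=1,2,\dots$, with batch $k$ ending at request number $2^{2^k}$. Serve batch $k$ by a fresh copy of $\mathcal A_\Lambda$ with $\Lambda=\lceil2^{k/(2\kappa)}\rceil$. This batch costs $\lesssim(2^k/k)\,\mathrm{OPT}$, and these bounds sum to $O(\log n/\log\log n)\,\mathrm{OPT}$. Optimality follows from Example 3.1.

We now describe the ideas behind Theorem 4.1. The algorithm uses nested grids whose side lengths are the powers of $\Lambda$. Each endpoint of a request climbs through the centers of larger and larger cubes, until it reaches the scale of the request. The two climbs are then joined. Inside a cube, all long-distance travel uses a finite family of segments, which we call tracks.

Suppose that nearly all the weight in a cube comes from points very close to one line. Any two separated heavy subcubes then determine this line so accurately that only $O(1)$ tracks can result. The heavy traffic shares these tracks, and we pay once for a range of about $\log\Lambda$ dyadic scales.

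The algorithm does not know which subcubes count as heavy, since this varies with the term of Lemma 2.1 under consideration. It therefore lets a subcube change its track only when some non-adjacent subcube outweighs it. We show that, for every threshold at once, only $O(1)$ heavy subcubes ever use a wrong track, and that each of them uses only one.

The analysis fixes a threshold $M$ and extracts from an arbitrary competing routing some networks that pass near most of the weight. Cubes in which these networks are not flat are charged to Theorem 1.1, at a loss of $\Lambda^\kappa$. What remains is a sum over the grids that does not involve the choice of tracks. Estimating it produces $g_f$ in general and $H_f$ for a single sink.

# A Technical Appendix

Throughout the appendix, we fix a sequence of at most $n$ requests and an arbitrary routing $(P_i)$ of it, with load $\lambda$. The algorithm has no access to this routing. For $M>0$, put
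$$K_M=\int\min(\lambda,M).$$

## A.1 Clustering Lemma

A path $P_i$ may alternate many times between heavy and light roads. The next lemma replaces all its heavy parts by one network. A reduction of this kind appears in Kumar, Gupta, and Roughgarden [15]. Our proof uses the moat growing of Goemans and Williamson [10], with budgets as in Bateni, Hajiaghayi, and Marx [4].

**Lemma A.1.** *For each $M>0$ there are a finite family $\mathcal T$ of networks and a choice of $T(i)\in\mathcal T$ for each request such that*
$$M\sum_{T\in\mathcal T}|T|\le3K_M\qquad\text{and}\qquad\sum_i w_i\delta_i\le2K_M,$$
*where $\delta_i=\operatorname{dist}(s_i,T(i))+\operatorname{dist}(t_i,T(i))$.*

*Proof.* Regard $\bigcup_iP_i$ as a finite graph in which each $P_i$ is a union of edges. An edge is *heavy* if its load is at least $M$, and *light* otherwise. Contract each component of the heavy subgraph, isolated vertices included, to a *node* $v$. Give $v$ a budget $b(v)$ equal to the length of that component, and extend $b$ additively to sets of nodes. If $e_i$ is the total length of the light edges of $P_i$, then
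$$K_M=M\sum_v b(v)+\sum_iw_ie_i.$$

We maintain a partition of the nodes into *clusters*, initially singletons. Each cluster $S$ has a variable $u_S$, initially $0$. Let $u[S]$ be the sum of $u_{S'}$ over all past and present clusters $S'\subseteq S$. A present cluster is *active* if $u[S]<b(S)$.

Raise the variables of all active clusters at unit speed. Whenever a light edge $e$ between two different present clusters satisfies
$$\sum_{S:\ e\text{ leaves }S}u_S=|e|,$$
record $e$ and merge the two clusters. Stop when no cluster is active. At all times $u[S]\le b(S)$ for every cluster, and the displayed sum is at most $|e|$ for every light edge.

Call a past or present cluster *spent* if $u[S]=b(S)$. As long as some spent cluster has exactly one recorded edge leaving it, delete that edge. Let $\mathcal T$ consist of the components of the graph formed by the heavy edges and the surviving recorded edges.

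At any time during the growth, the edges that ultimately survive form a forest on the clusters then present. No inactive cluster is a leaf of this forest, so the active clusters have average degree at most $2$. Integrating over time shows that the surviving edges have total length at most $2\sum_Su_S\le2\sum_vb(v)$. This gives the first inequality.

Now fix $i$, and let $A$ be the set of nodes visited by $P_i$. A cluster *cuts* $A$ if it contains some but not all of $A$. A light edge of $P_i$ leaves each such cluster, so
$$\sum_{S\text{ cuts }A}u_S\le e_i.$$
Call a node of $A$ *lost* if it lies in a spent cluster that cuts $A$. Let $S$ be a maximal spent cluster that cuts $A$. The variables of the clusters inside $S$ that miss $A$ sum to at most $b(S\setminus A)$. The variables of the other clusters inside $S$, all of which cut $A$, therefore sum to at least $b(S\cap A)$. The maximal clusters $S$ are disjoint, so the lost nodes have total budget at most $e_i$.

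No spent cluster separates two nodes of $A$ that are not lost. The final clusters are spent, so any two such nodes are joined by a path of recorded edges. No edge of this path is ever deleted. Indeed, at the first such deletion, the path would cross the boundary of a spent cluster exactly once, and that cluster would separate its ends.

Thus the nodes of $A$ that are not lost lie in one member of $\mathcal T$, which we take as $T(i)$. If every node of $A$ is lost, let $T(i)$ be the member containing $s_i$. In either case, the parts of $P_i$ before its first visit to $T(i)$ and after its last visit use only light edges and heavy edges in lost nodes. Since $P_i$ is simple, $\delta_i\le2e_i$. □

## A.2 The Construction

**Blocks and tracks.** For $j\in\mathbb Z$, let $\mathcal Q_j$ consist of the cubes $\Lambda^j(z+[0,1)^d)$ with $z\in\mathbb Z^d$. Let $Q_j(x)$ be the cube of $\mathcal Q_j$ that contains $x$, and let $c(Q)$ be the center of $Q$.

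We call a cube $B\in\mathcal Q_{j+1}$ a *block*, and the cubes of $\mathcal Q_j$ inside it its *cells*. Blocks with the same side length form a *level*. Two cells *touch* if their closures meet. We write
$$R_B=\Lambda^{j+1},\qquad r_B=\Lambda^j,$$
and drop the subscripts when $B$ is understood. Let $D_B$ be the closed ball of radius $2\sqrt d\,R$ about $c(B)$, and let $2D_B$ be the concentric ball of twice that radius.

For distinct $a,b\in D_B$, let $u$ and $v$ be the points where the line through $a$ and $b$ meets the boundary of $2D_B$. The *track* $\tau_B(a,b)$ is the segment from $c(Q_j(u))$ to $c(Q_j(v))$. It has length $O(R)$ and passes within $\sqrt d\,r/2$ of both $a$ and $b$. A block has $O(\Lambda^{2d})$ different tracks.

The *link* from $p$ to $p'$ along a track $\tau$ consists of three segments. It runs from $p$ to the nearest point of $\tau$, then along $\tau$ to the point nearest $p'$, and then to $p'$. Its length is at most
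$$\operatorname{dist}(p,\tau)+|p-p'|+\operatorname{dist}(p',\tau).$$

**The route.** Let $(s,t,w)$ be the $i$th request, and choose $J$ with $\Lambda^J\le|s-t|<\Lambda^{J+1}$. The route consists of the following pieces.

1. *Stubs.* For each $x\in\{s,t\}$, take the segment from $x$ to $c(Q_{J-i}(x))$.
2. *Climbs.* For each $x\in\{s,t\}$ and each $j$ with $J-i\le j<J$, put $q=Q_j(x)$ and $B=Q_{j+1}(x)$. Take the link from $c(q)$ to $c(B)$ along the track $\tau(q)$ chosen below.
3. *Crossing.* Put $B=Q_{J+1}(s)$. Take the link from $c(Q_J(s))$ to $c(Q_J(t))$ along $\tau_B(s,t)$.

A climb or crossing is a *move* of weight $w$ in the indicated block $B$. A climb has one *end*, the point $x$, and has *size* $\sigma=R_B$. A crossing has the two ends $s$ and $t$, and has size $\sigma=|s-t|$.

**Choosing the track of a climb.** Each cell $q$ of a block $B$ stores three things:

- the total weight $W(q)$ of the climbs made from $q$ so far;
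- the weighted centroid $m(q)\in q$ of their ends, if $W(q)>0$;
- a track $\tau(q)$ of $B$, initially arbitrary.

Climbs are processed one at a time. A climb from $q$ is handled as follows.

> **Step 1.** Let $W^-$ be the current value of $W(q)$. Then update $W(q)$ and $m(q)$ to include the new climb.
>
> **Step 2.** Among the cells of $B$ that do not touch $q$, let $q'$ have the largest weight. If $q'$ exists and $W(q')>W^-$, *reset* $\tau(q)$ to $\tau_B(m(q),m(q'))$.
>
> **Step 3.** Use the track $\tau(q)$.

This completes the definition of $\mathcal A_\Lambda$. Two properties follow directly from it.

**M1.** A move in $B$ has all its ends in $D_B$ and at least one end in $B$. Its size satisfies $r_B\le\sigma\le R_B$ and $\sigma\le|s-t|$. Its link has length $O(\sigma)$.

**M2.** A request has at most two moves at each level. For every $a>0$, the sizes $\sigma\le a$ of its moves sum to at most $5a$, and the side lengths $R_B\le a$ of their blocks sum to at most $4a$.

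## A.3 The Proof

Fix $M>0$. For a block $B$, let $\lambda_B(z)$ be the total weight of the moves in $B$ whose links contain $z$. Put
$$c_B=\int\min(\lambda_B,M),\qquad V_B=\sum_{\text{moves in }B}w\sigma.$$
All sums over blocks are over the finitely many blocks that have a move.

We first study one block $B$ and one line $\ell$. Put $\varepsilon=r/\Lambda$. Call a track *true* if it equals $\tau_B(a,b)$ for some $a,b\in D_B$ that satisfy $|a-b|\ge r$ and lie within $(1+\sqrt d)\varepsilon$ of $\ell$.

**Lemma A.2.** *There are $O(1)$ true tracks.*

*Proof.* Let $a,b$ be as in the definition, and let $u=a+\xi(b-a)$ lie on the boundary of $2D_B$. Then $|\xi|\lesssim\Lambda$. The displacement of a point from $\ell$ is an affine function of the point, so
$$\operatorname{dist}(u,\ell)\le(1+2|\xi|)(1+\sqrt d)\varepsilon\lesssim r.$$

Let $A=2\sqrt d\,R$ be the radius of $D_B$, and let $h=\operatorname{dist}(c(B),\ell)$. Since $(1+\sqrt d)\varepsilon\le A/4$, we have $h\le5A/4$. Hence $z_0=(4A^2-h^2)^{1/2}\ge A$.

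Parametrize $\ell$ by signed distance from its point nearest $c(B)$, and let $z$ be the coordinate of the projection of $u$ onto $\ell$. By the Pythagorean theorem, $z^2+h^2=(2A+O(r))^2$. Thus $|z^2-z_0^2|\lesssim rA$, and so $\big||z|-z_0\big|\lesssim r$. Both endpoints of a true track are therefore centers of grid cubes of side $r$ within $O(r)$ of one of two fixed points. □

Call a move in $B$ an *outlier* if one of its ends is farther than $\varepsilon$ from $\ell$. Let $W_B(\ell)$ be the total weight of the outliers over the entire request sequence.

**Lemma A.3.** *Every block $B$ satisfies $c_B\lesssim\Lambda^{3d}MR$. Moreover, for every line $\ell$,*
$$c_B\lesssim\min(MR,V_B)+\Lambda^{d+1}R\,W_B(\ell).$$

*Proof.* Every link in $B$ lies in the union of the $O(\Lambda^{2d})$ tracks and the shortest segments to them from $O(\Lambda^d)$ centers. Each of these segments and tracks has length $O(R)$. This proves the first bound.

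For the second, put $\theta=\Lambda W_B(\ell)$. Suppose that $W(q)>\theta$ at some time. Then $q$ contains the end of a climb that is not an outlier, so all of $q$ lies within $\varepsilon+\sqrt d\,r$ of $\ell$. The outliers make up less than a fraction $1/\Lambda$ of $W(q)$. Since distance to $\ell$ is a convex function,
$$\operatorname{dist}(m(q),\ell)\le\varepsilon+\sqrt d\,r/\Lambda=(1+\sqrt d)\varepsilon.$$
Cells that do not touch are at least $r$ apart. So a reset made when both $W(q)>\theta$ and $W(q')>\theta$ gives $q$ a true track that passes within $\sqrt d\,r$ of $c(q)$. Call such a reset *good*.

Call a climb from $q$ *heavy* if $W(q)>\theta$ after Step 1. The climbs that are not heavy have total weight at most $\Lambda^d\theta$. If there is a heavy climb, let $q_0$ be the cell of the first one. We make two observations.

- Suppose that $q$ does not touch $q_0$. At the first heavy climb from $q$ we have $W^-\le\theta<W(q_0)\le W(q')$. So a reset takes place, and it is good.
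- For any cell $q$, every reset after its first heavy climb is good, because then $W(q')>W^->\theta$.

Hence every heavy climb uses a track obtained by a good reset, with one exception. Each of the at most $3^d$ cells touching $q_0$ may use one other track, namely the one it holds just after its first heavy climb. The exceptional climbs use at most $3^d$ distinct links, of total length $O(R)$.

Consider the remaining heavy climbs, together with the crossings that are not outliers. By M1, these crossings also use true tracks. All these links lie in the union of:

- the $O(1)$ true tracks;
- one segment of length $O(R)$ from each true track to $c(B)$;
- segments of length $O(r)$ from true tracks to centers of grid cubes of side $r$, at most one for each track and cube.

Each cube in the last item contains a point of $D_B$ within $\varepsilon$ of $\ell$, so there are $O(\Lambda)$ such cubes. The whole union has length $O(R)$.

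Thus the heavy climbs and the crossings that are not outliers contribute $O(MR)$ to $c_B$. All other moves have total weight at most $\Lambda^d\theta+W_B(\ell)$ and links of length $O(R)$. Therefore
$$c_B\lesssim MR+\Lambda^{d+1}R\,W_B(\ell).$$
By M1 we also have $c_B\lesssim V_B$, and the lemma follows. □

Let $\lambda_{\mathcal A}$ be the load of the algorithm, and put
$$U_M=\sum_B\min(MR_B,V_B).$$

**Lemma A.4.** $\displaystyle\int\min(\lambda_{\mathcal A},M)\lesssim\Lambda^{\kappa}K_M+U_M.$

*Proof.* For each $i$ we have $K_M\ge\min(w_i,M)|s_i-t_i|$. The two stubs of request $i$ have total length at most $\sqrt d\,2^{-i}|s_i-t_i|$, so all the stubs together cost $O(K_M)$. By subadditivity, it remains to bound $\sum_Bc_B$.

Take $\mathcal T$, $T(i)$, and $\delta_i$ from Lemma A.1. Call two members $T,T'$ of $\mathcal T$ adjacent if
$$\operatorname{dist}(T,T')\le16\sqrt d\,\Lambda\min(|T|,|T'|).$$
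Choose a rooted spanning tree in each component of this adjacency graph, and join every non-root member $T$ to its parent by a shortest segment. That segment has length at most $16\sqrt d\,\Lambda|T|$. We obtain one network $\Gamma$ for each component, and
$$\sum_\Gamma|\Gamma|\lesssim\Lambda K_M/M.\tag{A.1}$$

Call a move of request $i$ in a block $B$ *remote* if $\delta_i>r_B/(2\Lambda)$, that is, if $R_B<2\Lambda^2\delta_i$. By M2,
$$\sum_{\text{remote moves}}w_iR_B\le8\Lambda^2\sum_iw_i\delta_i\lesssim\Lambda^2K_M.\tag{A.2}$$

If a move of request $i$ in $B$ is not remote, then $T(i)$ meets $2D_B$, and
$$|T(i)|\ge|s_i-t_i|-\delta_i\ge r/2.$$
The ball $2D_B$ has diameter $8\sqrt d\,\Lambda r$, so any two of these networks $T(i)$ are equal or adjacent. They therefore lie in a single one of the networks $\Gamma$, which we call $\Gamma_B$. Every end of a move in $B$ that is not remote lies within $r/(2\Lambda)$ of $\Gamma_B\cap2D_B$.

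Call $B$ *flat* if all its moves are remote, or if $\Gamma_B\cap2D_B$ lies within $r/(2\Lambda)$ of a line. A flat block has a line for which every outlier is remote. Lemma A.3 and (A.2) then give
$$\sum_{B\text{ flat}}c_B\lesssim U_M+\Lambda^{d+3}K_M.$$

If $B$ is not flat, let $Q$ be the dyadic cube containing $c(B)$ with $4\sqrt d\,R\le\ell(Q)<8\sqrt d\,R$. Then $2D_B\subseteq3Q$, so $\beta_{\Gamma_B}(Q)\gtrsim\Lambda^{-2}$. Each dyadic cube arises in this way from $O(1)$ blocks. By Theorem 1.1 and (A.1),
$$\sum_{B\text{ not flat}}R_B\lesssim\Lambda^4\sum_\Gamma\sum_Q\beta_\Gamma(Q)^2\ell(Q)\lesssim\Lambda^5K_M/M.$$
By the first bound in Lemma A.3, these blocks contribute $O(\Lambda^{3d+5}K_M)$. □

We now estimate $U_M$, first for arbitrary requests.

**Lemma A.5.** *If $L=\Lambda+\log n/\log\Lambda$, then $U_M\lesssim K_{LM}$.*

*Proof.* Apply Lemma A.1 with threshold $LM$, and put $S=\sum_{T\in\mathcal T}|T|$. Then $LMS\le3K_{LM}$.

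By M2, the moves with $\sigma\le2\delta_i$ contribute at most $10\sum_iw_i\delta_i\lesssim K_{LM}$ to $\sum_BV_B$. This accounts for the blocks that have only such moves. It suffices to prove that the side lengths of the other blocks sum to $O(LS)$.

In each of these blocks $B$, choose a move with $\sigma>2\delta_i$, and put $T_B=T(i)$. By M1,
$$\operatorname{diam}T_B\ge\sigma-\delta_i\ge r_B/2,\qquad\operatorname{dist}(T_B,B)\le R_B/2.$$

First suppose that $\operatorname{diam}T_B<R_B$. Then $R_B$ lies between $\operatorname{diam}T_B$ and $2\Lambda\operatorname{diam}T_B$. A given $T\in\mathcal T$ occurs in this way at $O(1)$ levels, and for $O(1)$ blocks at each of them. The side lengths of these blocks sum to $O(\Lambda S)$.

Now suppose that $\operatorname{diam}T_B\ge R_B$. Then $R_B\le S$, and $T_B$ has length at least $R_B/2$ within distance $R_B$ of $B$. At a fixed level these neighborhoods have bounded overlap, so each level contributes $O(S)$. At most $1+\log n/\log\Lambda$ levels have $S/n\le R_B\le S$. Each lower level has at most $2n$ blocks, so the lower levels together contribute at most $4S$. □

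With a common sink, a road of load $M\Lambda^k$ is responsible on average for only $O(k+1)$ levels. The next lemma makes this precise.

**Lemma A.6.** *Suppose that $t_i=o$ for all $i$. Let $N$ be the least power of $2$ with $N\ge1+\log n/\log\Lambda$. Then*
$$U_M\lesssim\Lambda K_M+\sum_{k=0}^N\int\min(\Lambda^{-k}\lambda,M).$$

*Proof.* Write $N=2^{p-1}$. Put $k_0=0$ and $k_m=2^{m-1}$ for $1\le m\le p$, and let
$$a_m=\int\min(\Lambda^{-k_m}\lambda,M)=\Lambda^{-k_m}K_{M\Lambda^{k_m}}.$$
The integrals in the statement are nonincreasing in $k$, so their sum is at least $\frac14\sum_m2^ma_m$. It suffices to show that
$$U_M\lesssim\Lambda K_M+\sum_{m=0}^p2^ma_m.$$

Apply Lemma A.1 with threshold $M\Lambda^{k_m}$. Keep those $T\in\mathcal T$ with $\operatorname{dist}(o,T)\le|T|$, and join each to $o$ by a shortest segment. Let $T_m$ be the resulting network, with $T_m=\{o\}$ if nothing is kept. If $T(i)$ is not kept, then $|T(i)|<\delta_i$, so $|s_i-o|\le2\delta_i$. Hence
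$$M|T_m|\le6a_m,\qquad\sum_iw_i\Lambda^{-k_m}\operatorname{dist}(s_i,T_m)\le4a_m.\tag{A.3}$$

Call a block *central* if $\operatorname{dist}(o,B)\le4R_B$. Each level has $O(1)$ central blocks. A move with $\operatorname{dist}(s_i,T_0)\ge r_B/2$ has size at most $2\Lambda\operatorname{dist}(s_i,T_0)$. By M2 and (A.3), such moves contribute $O(\Lambda K_M)$ to $\sum_BV_B$. If a block has any other move, then
$$|T_0|\ge|s_i-o|-r_B/2\ge r_B/2,$$
so $R_B\le2\Lambda|T_0|$. Summing a geometric series, we see that the central blocks contribute $O(\Lambda K_M)$ to $U_M$.

In a block that is not central, every move is a climb whose end is a source $s_i\in B$. By M2 and (A.3), the climbs with $R_B\le\Lambda^{-k_m}\operatorname{dist}(s_i,T_m)$ for some $m$ contribute $O(\sum_ma_m)$ to $\sum_BV_B$. The blocks with $R_B<|T_p|/n$ contribute at most $4M|T_p|\lesssim a_p$ to $\sum_BMR_B$.

Let $\mathcal B$ be the set of blocks not yet accounted for. Each $B\in\mathcal B$ has $R\ge|T_p|/n$ and contains a source $x$ such that
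$$|x-o|>4R,\qquad d_m:=\operatorname{dist}(x,T_m)<R\Lambda^{k_m}\quad(0\le m\le p).$$
By (A.3), it remains to prove that
$$\sum_{B\in\mathcal B}R_B\lesssim\sum_{m=0}^p2^m|T_m|.\tag{A.4}$$

Fix $B\in\mathcal B$ and such a source $x$. Put $d'_m=\min(d_m,3R)$ for $m\le p$, put $d'_{p+1}=3R$, and let $\eta_m=d'_{m+1}-d'_m$. Since $d_0<R$, we have $\sum_{m=0}^p\eta_m>2R$. Call $m$ *large* if $\eta_m\ge2^{-m-1}R$. The $\eta_m$ with $m$ large sum to more than $R$.

Let $m$ be large, so that $d_m\le3R-\eta_m$. Let $y$ be a point of $T_m$ nearest $x$, and let $E_{B,m}$ be the part of $T_m$ within $\eta_m/2$ of $y$. The network $T_m$ contains $o$, and
$$|y-o|>4R-d_m\ge R+\eta_m.$$
Hence $|E_{B,m}|\ge\eta_m/2$ and $|T_m|\ge R$. In particular,
$$R_B\le2\sum_{m\text{ large}}|E_{B,m}|.\tag{A.5}$$

We claim that, for each $m$, a point $z$ lies in $O(2^m)$ of the sets $E_{B,m}$. If $z\in E_{B,m}$, then $|z-x|\le3R$, which allows $O(1)$ blocks at each level. So we need only count levels.

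If $m=p$, then $|T_p|/n\le R\le|T_p|$, which allows at most $N$ levels. If $m<p$, then
$$\operatorname{dist}(z,T_{m+1})\ge d_{m+1}-d_m-\eta_m/2\ge\eta_m/2\ge2^{-m-2}R,$$
while
$$\operatorname{dist}(z,T_{m+1})\le d_{m+1}+3R\le4R\Lambda^{2^m}.$$
For a given $z$, these bounds allow at most $2^m+m+5$ levels. This proves the claim, and summing (A.5) over $\mathcal B$ gives (A.4). □

*Proof of Theorem 4.1.* Let $L=\Lambda+\log n/\log\Lambda$. Since $K_{LM}=L\int\min(\lambda/L,M)$, Lemmas A.4 and A.5 show that, for every $M>0$,
$$\int\min(\lambda_{\mathcal A},M)\lesssim\Lambda^\kappa\int\min(\lambda,M)+L\int\min(\lambda/L,M).$$
The loads take finitely many values, and neither they nor the implied constant depend on $M$. By Lemma 2.1,
$$\int f(\lambda_{\mathcal A})\lesssim\Lambda^\kappa\int f(\lambda)+L\int f(\lambda/L)\le\big(\Lambda^\kappa+g_f(L)\big)\int f(\lambda).$$
By (3.1), $g_f(L)\le2\Lambda+2g_f(1+\log n/\log\Lambda)$. Taking the infimum over all routings proves the first assertion.

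For a common sink, Lemmas A.4, A.6, and 2.1 give in the same way
$$\int f(\lambda_{\mathcal A})\lesssim\Lambda^\kappa\int f(\lambda)+\int\sum_{k=0}^Nf(\Lambda^{-k}\lambda).$$
Let $N_0=\lfloor\log n/\log\Lambda\rfloor$, so that $N+1\le5(N_0+1)$. For $x>0$, monotonicity of $f$ gives
$$\begin{aligned}
\sum_{k=0}^Nf(\Lambda^{-k}x)&\le5\sum_{k=0}^{N_0}f(\Lambda^{-k}x)\\
&\le5f(x)+\frac5{\log\Lambda}\int_{x/n}^xf(y)\,\frac{dy}y\\
&\le5\Big(1+\frac{H_f(n)}{\log\Lambda}\Big)f(x).
\end{aligned}$$
Taking the infimum over all routings proves the second assertion. □
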